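# Sparse grids are optimal in the uniform norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smolyak's sparse-grid algorithm recovers a $d$-variate function with bounded mixed derivative of order $r$ from $n$ values with uniform error $O(n^{-r}(\log n)^{(d-1)(r+1)})$. We prove that this order is optimal in every dimension, even among nonlinear algorithms that use $n$ adaptively chosen linear functionals. More generally, we find the order of the sampling numbers, linear widths and Gelfand widths of $\mathbf W^r_p$ in $L_\infty$ for $2<p\le\infty$. We also find the order of the Kolmogorov widths of $\mathbf W^r_1$ in $L_q$ for $1\le q<2$, and of $\mathbf H^r_p$ in $L_q$ for $1<q<p<2$. The main tool is a correction theorem that removes the peaks of a sum of functions on dyadic boxes while preserving as many linear constraints as there are boxes.

## 1. Introduction

### Setting

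Fix $d\ge2$. Functions are real-valued on $\mathbb T^d=[0,1)^d$. For $r>0$ and a fixed phase $\vartheta\in\mathbb R$, put
$$F(t)=1+2\sum_{k\ge1}k^{-r}\cos(2\pi kt-\vartheta),\qquad \mathbf W^r_p=\{F^{\otimes d}*g:\|g\|_{L_p}\le1\}.$$
For integer $r$ and $\vartheta=r\pi/2$, this is the class with bounded mixed derivative.

Let $R_t$, $t\in\mathbb N_0^d$, be the dyadic de la Vallée Poussin blocks, and write $|t|=t_1+\dots+t_d$. The Besov class $\mathbf B^r_{p,\theta}$ is the unit ball of the norm $\|(2^{r|t|}\|R_tf\|_{L_p})_t\|_{\ell_\theta}$. The Nikol'skii class is $\mathbf H^r_p=\mathbf B^r_{p,\infty}$.

For a class $\mathbf F$ and a space $L_q$, we use the following quantities:

- $d_n$ and $\lambda_n$ are the Kolmogorov and linear widths.
- $\varrho_n$ and $\varrho_n^o$ are the least worst-case errors of linear and of arbitrary algorithms using $n$ function values.
- $c_n=\inf_{\Lambda_1,\dots,\Lambda_n}\sup\{\|f\|_{L_q}:f\in\mathbf F,\ \Lambda_if=0\text{ for all }i\}$ is the Gelfand width, where the $\Lambda_i$ are linear functionals.

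We have $d_n\le\lambda_n\le\varrho_n$, $c_n\le\lambda_n$ and $c_n\le\varrho_n^o\le\varrho_n$. Every deterministic algorithm using $n$ adaptively chosen linear functionals has error at least $c_n$. Indeed, it cannot distinguish $f$ from $-f$ if $f$ is annihilated by the functionals it chooses for the input $0$.

Throughout, $\mathsf L=(\log n)^{d-1}$.

### Known results

Smolyak's algorithm [14] gives, for $1\le p,\theta\le\infty$,
$$
\begin{aligned}
\varrho_n(\mathbf B^r_{p,\theta},L_\infty)&\lesssim(\mathsf L/n)^{r-1/p}\,\mathsf L^{1-1/\theta}&&(r>1/p),\\
\varrho_n(\mathbf B^r_{1,\theta},L_1)&\lesssim(\mathsf L/n)^{r}\,\mathsf L^{1-1/\theta}&&(r>1).
\end{aligned}\tag{1}
$$
These bounds come from work of Temlyakov, Dinh Dũng, Sickel, T. Ullrich and Byrenheid; see [3, 5, 13] and [6, Ch. 5]. They apply to Sobolev classes through the embeddings $\mathbf W^r_p\subset C\mathbf B^r_{p,p}$ for $2\le p\le\infty$ and $\mathbf W^r_1\subset C\mathbf H^r_1$.

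Kudryavtsev [9] proved upper bounds of this type for the recovery of derivatives on domains. His lower bounds exclude the error norms $L_1$ and $L_\infty$.

For Sobolev classes in $L_\infty$, a matching lower bound was known only for $p=2$ (Temlyakov [15]). For $\mathbf B^r_{\infty,\theta}$ it was known when $d=2$ or $\theta=1$; see [6, 12].

In other norms sparse grids can be beaten. This happens in $L_2$ [4, 8], and recent preprints [16, 17] improve on them in $L_p$ for finite $p$.

Bilyk, Neumayer and T. Ullrich [1] recently proved that $d_n(\mathbf W^r_p,L_\infty)\asymp(\mathsf L/n)^r\sqrt{\log n}$ for $2\le p<\infty$ and $r>1/2$. This is of smaller order than the sparse-grid error, so Kolmogorov widths cannot decide whether sparse grids are optimal.

### New results

**Theorem 1.** Let $2<p\le\infty$ and $r>1/p$. For $\mathbf W^r_p$ in $L_\infty$,
$$c_n\asymp\lambda_n\asymp\varrho_n^o\asymp\varrho_n\asymp(\mathsf L/n)^{r-1/p}\,\mathsf L^{1-1/p}.$$

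For $p=\infty$ the order is $n^{-r}(\log n)^{(d-1)(r+1)}$. In particular, the familiar sparse-grid rate $n^{-2}(\log n)^{3(d-1)}$ for bounded second mixed derivatives [2] is optimal.

**Theorem 2.** Let $1\le q<2$ and $r>1-1/q$. Then
$$d_n(\mathbf W^r_1,L_q)\asymp\lambda_n(\mathbf W^r_1,L_q)\asymp(\mathsf L/n)^{r-1+1/q}\,\mathsf L^{1/q}.$$
For $r>1$ we also have $\varrho_n(\mathbf W^r_1,L_1)\asymp(\mathsf L/n)^r\,\mathsf L$.

**Theorem 3.** Let $1<q<p<2$ and $r>0$. Then
$$d_n(\mathbf H^r_p,L_q)\asymp\lambda_n(\mathbf H^r_p,L_q)\asymp(\mathsf L/n)^r\,\mathsf L^{1/p}.$$

**Corollary 4.**

(a) Let $2<p\le\infty$, $1\le\theta\le p$ and $r>1/p$. For $\mathbf B^r_{p,\theta}$ in $L_\infty$, the quantities $c_n,\lambda_n,\varrho_n^o,\varrho_n$ all have order $(\mathsf L/n)^{r-1/p}\mathsf L^{1-1/\theta}$.

(b) Let $1\le\theta\le\infty$ and $r>0$. For $\mathbf B^r_{1,\theta}$ in $L_1$, the widths $d_n,\lambda_n$ have order $(\mathsf L/n)^r\mathsf L^{1-1/\theta}$. So does $\varrho_n$ if $r>1$.

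In terms of the open problems of Dũng, Temlyakov and Ullrich [6]:

- Theorems 1 and 2 settle the endpoints $p=\infty$ and $p=1$ of the problem of finding $\varrho_n(\mathbf W^r_p,L_p)$ (Outstanding Open Problem 1.4).
- Theorem 2 solves Open Problem 4.4.
- Theorem 3 solves Open Problem 4.5 for $q>1$.

The widths in Corollary 4(b) are listed as open in [12]. We do not determine $d_n(\mathbf H^r_p,L_1)$ for $1<p<2$, or the sampling numbers in $L_\infty$ for $p<2$.

All the upper bounds above are known. They follow from (1) and from linear approximation by hyperbolic cross polynomials [6, Ch. 4]. Our contribution is the lower bounds.

### Method

We start with one oscillating function for each dyadic box of volume $2^{-\ell}$. We modify these functions by an orthogonal projection so that the given functionals vanish on them, and we add up those whose boxes contain a point $x$. A trace estimate shows that the convolution of this sum with $F^{\otimes d}$ is large at $x$, for some $x$. Projection and averaging arguments of this kind go back to Gluskin and Galeev; see [7, 11].

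The difficulty is that the sum has high peaks where boxes overlap, and cutting them off violates the constraints. Section 3 shows how to cut them off and restore the constraints at the cost of a constant factor.

## 2. Dyadic boxes

Fix $\ell\in\mathbb N$, and let $\mu$ be $2^\ell$ times Lebesgue measure. We write $\|\cdot\|_p$ for the norm of $L_p(\mu)$, and keep $\|\cdot\|_{L_p}$ for Lebesgue measure. For a coefficient vector, $|c|$ is the Euclidean norm.

Let $\mathcal D$ be the set of half-open dyadic boxes $I$ with $\mu(I)=1$. A box with sides $2^{-s_1},\dots,2^{-s_d}$ has *shape* $s$, where $|s|=\ell$. The numbers of shapes and of boxes are
$$M=\binom{\ell+d-1}{d-1}\asymp\ell^{d-1},\qquad N=2^\ell M.$$
Every point lies in exactly one box of each shape.

Define $\Delta(I,I')\in\{0,\dots,\ell,\infty\}$ by $\mu(I\cap I')=2^{-\Delta(I,I')}$, and put $\nu(k)=(2k+1)^d$. If $\Delta(I,I')\le k$, the two shapes differ by at most $k$ in each coordinate. Hence, for fixed $I$:

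- **(G1)** Any point lies in at most $\nu(k)$ boxes $I'$ with $\Delta(I,I')\le k$.
- **(G2)** At most $\nu(k)2^k$ boxes $I'$ satisfy $\Delta(I,I')\le k$.

Here (G2) follows by integrating (G1) over $I$.

The next lemma is a variant of an inequality of Temlyakov [6, Ch. 2].

**Lemma 5.** For $2<v<\infty$ we have $\big\|\sum_I|c_I|1_I\big\|_v\le C(d,v)|c|$.

*Proof.* Let $w$ be the sum of the indicators of at most $m$ distinct boxes. Then $\mu\{w>0\}\le m$. If $w(y)>\nu(k)$, then by (G1) the point $y$ lies in two of these boxes with $\Delta>k$. So $\mu\{w>\nu(k)\}\le m^22^{-k}$. It follows that $\|w\|_v\lesssim m^{1/v}\log^d(2m)$.

Now let $|c|=1$. At most $4^{j+1}$ coefficients satisfy $2^{-j-1}<|c_I|\le2^{-j}$, and $\sum_j2^{-j}4^{j/v}(j+1)^d<\infty$. ∎

Taking $v=3$ and dualizing gives
$$\Big(\sum_{I\in\mathcal D}\Big(\int_I|u|\,d\mu\Big)^2\Big)^{1/2}\le C_0\|u\|_{3/2}.\tag{2}$$

## 3. The correction theorem

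Let $\mathcal F$ be the finite-dimensional space of functions that are constant on the dyadic cubes of side $2^{-2\ell}$. In this section all functions belong to $\mathcal F$, and all subsets of $\mathbb T^d$ are unions of these cubes.

**Theorem 6.** Let $2<v<\infty$ and $\delta>0$. There is $C=C(d,v,\delta)$ such that the following holds for every $\ell$ and every linear map $T:\mathcal F\to\mathbb R^n$ with $n\le N$.

There are sets $A_I\subset I$ with $\sum_I\mu(I\setminus A_I)\le\delta N$ that have the following property. Let $|h_I|\le1_{A_I}$, let $(z_{JI})$ be a $\mathcal D\times\mathcal D$ matrix whose rows and columns have Euclidean norm at most $1$, and put $\phi_J=\sum_Iz_{JI}h_I$.

Then there are sets $X_J\subset J$ with $\mu(J\setminus X_J)\le\delta$ such that, for every point $x$ and all signs $\sigma_J=\pm1$, the function
$$\Phi=\sum_{J:\,x\in X_J}\sigma_J\phi_J$$
has a modification $g\in\mathcal F$ satisfying
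$$Tg=T\Phi,\qquad\|g\|_\infty\le C,\qquad\|g\|_v\le CM^{1/v},\qquad\|g-\Phi\|_v\le\delta M^{1/v}.$$

The proof uses the following lemma. It says that, outside small exceptional sets, a function with small support has the same image under $T$ as a combination with small coefficients. The use of a maximal determinant follows Auerbach and Lewis [10].

**Lemma 7.** Let $T$ be as in Theorem 6, let $k\ge1$, and let $B_I\subset I$ for $I\in\mathcal D$. There are sets $A_I\subset B_I$ and functions $|G_{I,i}|\le1_{B_I}$, $1\le i\le k^2$, such that:

(i) $\sum_I\mu(B_I\setminus A_I)\le(2k^{-2}+2^{-k/2})N$.

(ii) If $|f|\le1_E$, where $E\subset A_I$ for some $I$ and $\mu(E)\le2^{-k}$, then $Tf=\sum_{I',i}c_{I',i}TG_{I',i}$ with $|c|\le2^{-k/4}$.

*Proof.* Fix $\eta>0$. Choose functions $|G_{I,i}|\le1_{B_I}$ that maximize the determinant of
$$\Sigma=\eta\,\mathrm{Id}+\sum_{I,i}(TG_{I,i})(TG_{I,i})^{\top}.$$
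Write $[a]^2=a^\top\Sigma^{-1}a$. Taking a trace gives $\sum_{I,i}[TG_{I,i}]^2\le n\le N$. Therefore at most $2N/k^2$ boxes satisfy $[TG_{I,i}]^2>1/2$ for all $i$. For these boxes put $A_I=\emptyset$.

For any other box, choose $i$ such that $a=TG_{I,i}$ has $[a]^2\le1/2$. Let $|f|\le1_{B_I}$ and $b=Tf$. Replacing $G_{I,i}$ by $f$ cannot increase the determinant, so
$$1\ge\frac{\det(\Sigma-aa^\top+bb^\top)}{\det\Sigma}=(1-[a]^2)(1+[b]^2)+(a^\top\Sigma^{-1}b)^2.$$
Thus $[Tf]\le1$ whenever $|f|\le1_{B_I}$.

Take a maximal collection of disjoint sets $E_1,\dots,E_m\subset B_I$ of measure at most $2^{-k}$, each carrying a function $|f_j|\le1_{E_j}$ with $[Tf_j]^2>2^{-k/2}$. Averaging the inequality $[T\sum_j\pm f_j]^2\le1$ over all signs gives $m\le2^{k/2}$. Put $A_I=B_I\setminus\bigcup_jE_j$. This gives (i). By maximality, every $f$ as in (ii) satisfies $[Tf]^2\le2^{-k/2}$.

For such an $f$, put $w=\Sigma^{-1}Tf$ and $c_{I',i}=w^\top TG_{I',i}$. Then
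$$Tf=\eta w+\sum_{I',i}c_{I',i}TG_{I',i},\qquad\eta|w|^2+|c|^2=[Tf]^2\le2^{-k/2}.$$
So (ii) holds up to an error of norm at most $\sqrt\eta$. Let $\eta\to0$ along a sequence for which the sets $A_I$ are constant and the functions $G_{I,i}$ converge. Compactness gives (ii) exactly. ∎

### Proof of Theorem 6

Fix $\xi\in(0,1)$ such that
$$\gamma:=1-4\xi-(2+4\xi)/v>0,$$
and fix an integer $\Lambda\ge60d/\xi$. We will take an integer $k_0$ large in terms of $d,v,\delta$ only. Implied constants in this proof depend only on $d$ and $v$.

**Step 1: the sets $A_I$.** Put $A_I^k=I$ for $k>d\ell$. For $k=d\ell,d\ell-1,\dots,k_0$, in this order, apply Lemma 7 with $B_I=A_I^{k+1}$. This gives sets $A_I^k\subset A_I^{k+1}$ and functions $G^k_{I,i}$. Put $A_I=A_I^{k_0}$. By Lemma 7(i), $\sum_I\mu(I\setminus A_I)\le\delta N$ when $k_0$ is large.

**Step 2: a replacement rule.** A *family of order $k$* is a collection $H=(H_I)_{I\in\mathcal D}$ with $|H_I|\le1_{A_I^{k+1}}$. The given collection $h$ is a family of order $k_0-1$.

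A *pattern of order $k$* is a dyadic box $Q\subset[0,1)^d$ of Lebesgue measure $|Q|=2^{-k}$ whose sides are all at least $2^{-\ell}$. Let $Q_I$ be its image under the natural affine map from $[0,1)^d$ onto $I$, so that $\mu(Q_I)=|Q|$. There are at most $\nu(k)2^k$ patterns of order $k$, and none if $k>d\ell$.

Let $Q$ have order $k\ge k_0$, and let $H$ have order less than $k$. Define families of order $k$ by
$$H_I^{(0)}=H_I1_{Q_I},\qquad H_I^{(i)}=G^k_{I,i}\quad(1\le i\le k^2).$$
Let $P$ be the orthogonal projection whose kernel is $\{c:\sum_{I,i}c_{I,i}TH_I^{(i)}=0\}$. Write $P^i_{II'}$ for its entry in row $(I,0)$ and column $(I',i)$. Then
$$T(H_I1_{Q_I})=\sum_{I',i}P^i_{II'}\,TH^{(i)}_{I'}.\tag{3}$$
The coefficient vector in (3) is the shortest one for which this identity holds. Since $H_I$ is supported in $A_I^k$, Lemma 7(ii) shows that its norm is at most $2^{-k/4}$.

So every entry of $P^i$ has modulus at most $2^{-k/4}$. The rows and columns of $P^i$ have Euclidean norm at most $1$. Consequently,
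$$\text{all row and column sums of }\big(|P^i_{II'}|^{10}\big)_{I,I'}\text{ are at most }2^{-2k}.\tag{4}$$

**Step 3: all possible replacements.** We build a forest that does not depend on $x$. Each node $\alpha$ has a *root* $J_\alpha\in\mathcal D$, a box $I_\alpha$, a family $H^\alpha$ with an assigned order, and a coefficient $c_\alpha$. Put
$$u_\alpha=c_\alpha H^\alpha_{I_\alpha},\qquad a_\alpha=|c_\alpha|.$$
Nodes are grouped into *packets*:

- The *initial packet* of $J$ has one node for each $I\in\mathcal D$. This node has root $J$, box $I$, family $h$ and coefficient $z_{JI}$.
- For each node $\alpha$ and each pattern $Q$ whose order $k$ exceeds that of $H^\alpha$, apply Step 2 to $H^\alpha$ and $Q$. The packet $(\alpha,Q)$ has one node for each $(I',i)$. This node has root $J_\alpha$, box $I'$, family $(H^\alpha)^{(i)}$ of order $k$, and coefficient $c_\alpha P^i_{I_\alpha I'}$.

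Nodes with different histories are distinct, and nodes with coefficient zero are discarded. Orders increase along each branch, so the forest is finite. We have $a_\alpha\le1$ for all nodes, and
$$T(u_\alpha1_{Q_{I_\alpha}})=\sum_{\beta\in(\alpha,Q)}Tu_\beta,\qquad\sum_{\beta\in(\alpha,Q)}a_\beta^2\le|Q|^{1/2}.\tag{5}$$

We claim that, for all $J$ and $I$,
$$\sum_{\alpha:\,J_\alpha=J}a_\alpha^{10}\le2,\qquad\sum_{\alpha:\,I_\alpha=I}a_\alpha^{10}\le2.\tag{6}$$
The family of a node is determined by the word $(Q_1,i_1,\dots,Q_m,i_m)$ in its history. Fix such a word. Form the matrix whose $(J,I)$ entry is the sum of $a_\alpha^{10}$ over the nodes with this word, root $J$ and box $I$. It is the product of $(|z_{JI}|^{10})$ and $m$ matrices of the form (4). Its row and column sums are therefore at most $\prod_j|Q_j|^2$.

Summing over all words bounds both sums in (6) by
$$\sum_{m\ge0}\Big(\sum_{k\ge k_0}(k^2+1)\nu(k)2^{-k}\Big)^m,$$
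which is at most $2$ when $k_0$ is large.

**Step 4: the sets $X_J$.** Write $J\sim_kJ'$ if there are nodes $\alpha,\beta$ with roots $J,J'$ such that
$$a_\alpha,a_\beta\ge2^{-k},\qquad\Delta(I_\alpha,I_\beta)\le k.$$
By (6) and (G2), each $J$ is related in this way to at most $4\nu(k)2^{21k}$ boxes $J'$. Put
$$X_J=J\setminus\bigcup_{k\ge k_0}\ \bigcup\{J':J'\sim_kJ,\ \Delta(J,J')>22k\}.$$
Then $\mu(J\setminus X_J)\le\sum_{k\ge k_0}4\nu(k)2^{-k}\le\delta$ when $k_0$ is large.

Now fix $x$ and the signs $\sigma_J$. Let $\mathcal R=\{J:x\in X_J\}$. It has at most $M$ elements. By (G1),
$$\#\{J'\in\mathcal R:J'\sim_kJ\}\le\nu(22k)\qquad(J\in\mathcal R,\ k\ge k_0).\tag{7}$$

**Step 5: removing overlaps.** For $j\ge0$, let $\mathcal N_j$ be the set of nodes with root in $\mathcal R$ and $2^{-j-1}<a_\alpha\le2^{-j}$. Put $m_j=\Lambda(j+k_0)$. By (6) and (7),
$$\#\{\beta\in\mathcal N_j:\Delta(I_\alpha,I_\beta)\le k\}\le\nu(22k)2^{10j+11}\qquad(\alpha\in\mathcal N_j,\ k\ge m_j).\tag{8}$$

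Fix $\alpha\in\mathcal N_j$. Consider each $\beta\in\mathcal N_j$ for which $k=\Delta(I_\alpha,I_\beta)$ satisfies $m_j<k<\infty$. In some coordinate $i$, the side of $I_\beta$ is at most $2^{-k/d}$ times that of $I_\alpha$. The slab
$$S=\{y\in I_\alpha:y_i\in(I_\beta)_i\}$$
contains $I_\alpha\cap I_\beta$ and has $\mu(S)\le2^{-k/d}$. Let $E_\alpha$ be the union of these slabs. By (8),
$$\sum_S\mu(S)^\xi\le\sum_{k>m_j}\nu(22k)2^{10j+11-\xi k/d}\lesssim2^{10j-\xi m_j/(2d)}\le2^{-20j-30k_0}.$$

Let $\mathcal S_i$ be the set of maximal slabs in direction $i$. The slabs in $\mathcal S_i$ are disjoint, so on $I_\alpha$ we have
$$1-1_{E_\alpha}=\prod_{i=1}^d\Big(1-\sum_{S\in\mathcal S_i}1_S\Big).$$
Expanding the product gives a set $\mathcal Q_\alpha$ of distinct patterns and signs $\sigma_{\alpha,Q}$ such that
$$1_{E_\alpha}=\sum_{Q\in\mathcal Q_\alpha}\sigma_{\alpha,Q}1_{Q_{I_\alpha}}.\tag{9}$$
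When $k_0$ is large,
$$\sum_{Q\in\mathcal Q_\alpha}|Q|^\xi\le\exp\Big(\sum_S\mu(S)^\xi\Big)-1\le2^{-k_0}a_\alpha^{20}.\tag{10}$$

Every $Q\in\mathcal Q_\alpha$ has larger order than $H^\alpha$. For initial nodes this holds because (10) gives $|Q|\le2^{-k_0}$. If $\alpha$ is not initial and $H^\alpha$ has order $k$, then $a_\alpha\le2^{-k/4}$ by (5), and (10) gives $|Q|\le2^{-5k}$. So the packet $(\alpha,Q)$ is defined in both cases.

We now *select* nodes and give them signs. Select the initial packet of each $J\in\mathcal R$, with sign $\sigma_J$. Whenever $\alpha$ is selected with sign $\sigma_\alpha$, select each packet $(\alpha,Q)$, $Q\in\mathcal Q_\alpha$, with sign $\sigma_\alpha\sigma_{\alpha,Q}$. Define
$$g=\sum_{\alpha\text{ selected}}\sigma_\alpha u_\alpha1_{I_\alpha\setminus E_\alpha}.$$
By (5) and (9), $\sigma_\alpha T(u_\alpha1_{E_\alpha})$ is the sum of $\sigma_\beta Tu_\beta$ over the selected children $\beta$ of $\alpha$. The sum for $Tg$ therefore telescopes, and $Tg=T\Phi$.

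**Step 6: the size of $g$.** We have $|g|\le\sum_jw_j$, where
$$w_j=\sum_{\alpha\in\mathcal N_j\text{ selected}}a_\alpha1_{I_\alpha\setminus E_\alpha}.$$

By (5), a packet $(\alpha,Q)$ meets $\mathcal N_j$ only if $|Q|>2^{-4(j+1)}$. By (6) and (10), each root $J\in\mathcal R$ satisfies
$$\sum_{\alpha:\,J_\alpha=J}\ \sum_{Q\in\mathcal Q_\alpha}|Q|^\xi\le1.$$
Hence at most $1+2^{4\xi(j+1)}$ selected packets with root $J$ meet $\mathcal N_j$. Each of them has at most $4^{j+1}$ nodes in $\mathcal N_j$, and at most $16(j+1)^2+1$ nodes with any given box. In particular,
$$\mu\{w_j>0\}\lesssim M2^{(2+4\xi)j}.$$

Suppose $y\in I_\alpha\setminus E_\alpha$ for some $\alpha\in\mathcal N_j$. By the definition of $E_\alpha$, every $\beta\in\mathcal N_j$ with $y\in I_\beta$ satisfies $\Delta(I_\alpha,I_\beta)\le m_j$. By (G1) there are at most $\nu(m_j)$ possibilities for its box. By (7) there are at most $\nu(22m_j)$ possibilities for its root. Therefore
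$$\|w_j\|_\infty\lesssim(j+k_0)^{2d+2}2^{-(1-4\xi)j}.$$
Together with the support estimate, this gives
$$\|w_j\|_\infty+M^{-1/v}\|w_j\|_v\lesssim(j+k_0)^{2d+2}2^{-\gamma j}.\tag{11}$$
Summing over $j$ proves the bounds on $\|g\|_\infty$ and $\|g\|_v$.

**Step 7: the size of $g-\Phi$.** Nodes that are not initial have $a_\alpha\le2^{-k_0/4}$. Thus
$$|g-\Phi|\le\sum_{j>k_0/4-1}w_j+\sum_{j\ge0}2^{-j}n_j,\qquad n_j=\sum_{\alpha\in\mathcal N_j\text{ initial}}1_{E_\alpha}.$$
By (11), the first sum has $L_v(\mu)$ norm at most $\delta M^{1/v}/2$ when $k_0$ is large.

The sum $n_j$ has at most $4^{j+1}M$ terms. By (9) and (10), $\mu\{n_j>0\}\le4M2^{-k_0}$.

An initial node is determined by its root and its box. So if $n_j(y)>\nu(k)\nu(22k)$ with $k\ge m_j$, then (G1) and (7) show that $y$ lies in the boxes of two initial nodes of $\mathcal N_j$ with $\Delta>k$. By (8), and since $k\ge60j$, the set of such $y$ has measure at most
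$$4^{j+1}M\sum_{k'>k}\nu(22k')2^{10j+11-k'}\lesssim M2^{-k/2}.$$
These two distribution estimates give
$$\|n_j\|_v\lesssim(j+k_0)^{2d}2^{-k_0/v}M^{1/v}.$$
The second sum therefore also has norm at most $\delta M^{1/v}/2$ when $k_0$ is large. This proves Theorem 6. ∎

## 4. Test functions

Let $K$ be convolution with $(F-1)^{\otimes d}$. Its Fourier multiplier is $\prod_j\kappa(k_j)$, where $\kappa(y)=|y|^{-r}e^{-i\vartheta\operatorname{sgn}y}$ and $\kappa(0)=0$. The operator $K$ maps the unit ball of $L_p$ into $2^d\mathbf W^r_p$.

Let $D_t$ be the Fourier projection onto the frequencies with $\lfloor2^{t_j-1}\rfloor\le|k_j|<2^{t_j}$ for all $j$. Put $S_m=\sum_{|t|\le m}D_t$; its rank is $O(2^mm^{d-1})$. For $1<q<\infty$, $2\le v<\infty$ and $m\ge1$ we use the standard estimates [6, Chs. 3–4]
$$\|KD_tg\|_{L_q}\lesssim2^{-r|t|}\|D_tg\|_{L_q},\qquad\|(\mathrm{Id}-S_m)Kg\|_{L_q}\lesssim2^{-rm}\|g\|_{L_q},\tag{12}$$
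$$\|(\mathrm{Id}-S_m)Kg\|_{L_\infty}\lesssim2^{-m(r-1/v)}m^{(d-1)(1-1/v)}\|g\|_{L_v}\qquad(r>1/v).\tag{13}$$
The estimates (12) follow from the Marcinkiewicz multiplier theorem. Estimate (13) follows from the Nikol'skii and Hölder inequalities together with $\sum_t\|D_tg\|_{L_v}^v\lesssim\|g\|_{L_v}^v$.

**Lemma 8.** Fix an integer $m>r$. For all large $\ell$ there are functions $\psi_I\in\mathcal F$ with $|\psi_I|\le1_I$ such that
$$\sum_I\int_I|K\psi_I|\,d\mu\gtrsim2^{-\ell r}N.\tag{14}$$
Moreover, for $1<q<\infty$ and every shape $s$,
$$\Big\|D_t\sum_{I\text{ of shape }s}c_I\psi_I\Big\|_q\lesssim\|c\|_{\ell_q}\prod_{j=1}^d2^{-m(s_j-t_j)_+-(t_j-s_j)_+/q}.\tag{15}$$

*Proof.* Let $\psi_0$ be $2^{-m}$ times the $m$-th difference, with step $1$, of $1_{[0,1)}$ on $\mathbb R$. Then $\kappa\widehat\psi_0$ is continuous, is not identically zero, and is $O(|y|^{-1-r})$ at infinity. Its inverse Fourier transform is therefore a nonzero continuous function.

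Put $\psi(t)=\psi_0(2^at-2^{a-1})$ for a large fixed integer $a$. Then $\psi$ is supported in $[0,1)$. By the homogeneity of $\kappa$, the inverse transform $\Psi$ of $\kappa\widehat\psi$ is not identically zero on $[0,1)$. Let $\psi_I$ be the copy of $\psi^{\otimes d}$ rescaled to $I$. It belongs to $\mathcal F$ if $\ell\ge a$.

In one variable, for $I=[0,h)$,
$$h^{-r}K\psi_I(ht)=h\sum_{k\in\mathbb Z}\kappa(hk)\widehat\psi(hk)e^{2\pi ihkt}\longrightarrow\Psi(t)\qquad(h\to0),$$
uniformly on $[0,1]$. Taking products gives $\int_I|K\psi_I|\,d\mu\gtrsim2^{-\ell r}$ whenever all $s_j$ exceed a fixed constant. For large $\ell$, at least half of the shapes have this property. This proves (14).

By Fubini's theorem, it suffices to prove (15) in one variable. Put $u=\sum c_I\psi_I$. If $t\le s$, write $u$ as an $m$-th difference with step $2^{-s-a}$ and apply Bernstein's inequality. If $t>s$, apply Jackson's inequality together with the step-function estimate
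$$\|u(\cdot+h)-u\|_{L_q}\lesssim(2^s|h|)^{1/q}\|u\|_{L_q}.$$
In both cases we use the uniform boundedness of $D_t$ on $L_q$. ∎

Since $m>r$, combining (12) with (15) and summing over $t$ gives
$$\|K\psi_I\|_{3/2}\lesssim2^{-\ell r},\qquad\|S_{\ell-b}K\psi_I\|_{3/2}\le\eta(b)2^{-\ell r},\tag{16}$$
where $\eta(b)\to0$ as $b\to\infty$, uniformly in $\ell$ and $I$.

## 5. Proofs of Theorems 1 and 2

**Proposition 9.** Let $2<p\le\infty$ and $r>1/p$. There are $\varepsilon,c>0$ such that the following holds for all large $\ell$. Given at most $\varepsilon N$ linear functionals on $\mathcal F$, some $g\in\mathcal F$ is annihilated by all of them and satisfies
$$\|g\|_{L_p}\le1,\qquad\|Kg\|_{L_\infty}\ge c\,2^{-\ell(r-1/p)}M^{1-1/p}.$$

*Proof.* If $p<\infty$, put $v=p$. Otherwise fix a finite $v>\max(2,1/r)$. Put
$$U=2^{\ell r}(\mathrm{Id}-S_{\ell-b})K.$$
By (14) and (16), there are $c_1,C_1>0$ such that, for all large $b$ and all large $\ell>b$,
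$$\|U\psi_I\|_{3/2}\le C_1,\qquad\sum_I\int_I|U\psi_I|\,d\mu\ge4c_1N.\tag{17}$$
These two constants do not depend on $b$. By (12) and (13),
$$\|Uu\|_{3/2}\le C_b\|u\|_{3/2},\qquad\|Uu\|_\infty\le C_bM^{1-1/v}\|u\|_v.\tag{18}$$
For $u\in\mathcal F$, the function $Uu$ is continuous.

Choose the parameters in the following order:

1. Take $\varepsilon\le1/2$ with $2C_0C_1\sqrt{2\varepsilon}\le c_1$, where $C_0$ is from (2).
2. Take $b$ so large that (17) holds and $\operatorname{rank}S_{\ell-b}\le\varepsilon N$.
3. Take $\delta\in(0,1)$ with $C_b\sqrt\delta\le C_1$ and $C_1\delta^{1/3}+C_b\delta^{2/3}\le c_1$.

Let $T$ consist of the given functionals together with the coordinates of $S_{\ell-b}$. It has at most $2\varepsilon N\le N$ components. Take the sets $A_I$ from Theorem 6, and put $h_I=\psi_I1_{A_I}$.

Let $P$ be the orthogonal projection of $\mathbb R^{\mathcal D}$ whose kernel is $\{c:T\sum_Ic_Ih_I=0\}$. Its Hilbert–Schmidt norm satisfies $\|P\|_{HS}^2=\operatorname{rank}P\le2\varepsilon N$. Put $z=\mathrm{Id}-P$ and $\phi_J=\sum_Iz_{JI}h_I$. Then $T\phi_J=0$ for every $J$.

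Take the sets $X_J$ from Theorem 6. With the convention $\operatorname{sgn}0=1$, define
$$\omega_J=1_{X_J}\operatorname{sgn}(U\psi_J),\qquad B_{JI}=\int\omega_J\,Uh_I\,d\mu.$$
Put $e_I=\mu(I\setminus A_I)\le1$. Then $\sum_Ie_I\le\delta N$ and $\|U(\psi_I-h_I)\|_{3/2}\le C_be_I^{2/3}$. By (2),
$$\|B\|_{HS}\le C_0(C_1+C_b\sqrt\delta)\sqrt N\le2C_0C_1\sqrt N.$$
By (17) and Hölder's inequality,
$$\operatorname{tr}B\ge(4c_1-C_1\delta^{1/3}-C_b\delta^{2/3})N\ge3c_1N.$$
It follows that
$$\int\sum_J\omega_J\,U\phi_J\,d\mu=\sum_{J,I}z_{JI}B_{JI}\ge\operatorname{tr}B-\|P\|_{HS}\|B\|_{HS}\ge2c_1N.$$

The total mass of $\mu$ is $2^\ell$. So there is a point $x$ at which the function $\Phi=\sum_J\omega_J(x)\phi_J$ satisfies $U\Phi(x)\ge2c_1M$.

Let $g$ be the modification of $\Phi$ given by Theorem 6. Then $Tg=0$, and by (18),
$$Ug(x)\ge2c_1M-C_b\delta M\ge c_1M.$$
Since $S_{\ell-b}g=0$, we have $Kg(x)\ge c_12^{-\ell r}M$. Finally, $\|g\|_{L_p}\le C(2^{-\ell}M)^{1/p}$, also when $p=\infty$. Normalizing $g$ completes the proof. ∎

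In each of the remaining proofs, given $n$, we take the least sufficiently large $\ell$ with $n\le\varepsilon N/2$. Then
$$M\asymp\mathsf L,\qquad2^\ell\asymp n/\mathsf L.$$

**Proof of Theorem 1.** Given functionals $\Lambda_1,\dots,\Lambda_n$, apply Proposition 9 to $\Lambda_i\circ K$. The function $2^{-d}Kg$ belongs to $\mathbf W^r_p$ and is annihilated by every $\Lambda_i$. This proves the lower bound for $c_n$, and hence for the other three quantities. The upper bound is (1). ∎

**Proof of Theorem 2.** Let $V\subset L_q$ have dimension at most $\varepsilon N$. Apply Proposition 9 with $p=q'$ to the functionals $g\mapsto(u*g)(0)$, where $u$ runs through a basis of $V$. For $u\in V$ and $\|\varphi\|_{L_1}\le1$,
$$\|K\varphi-u\|_{L_q}\ge|(K\varphi*g)(0)|=|(\varphi*Kg)(0)|.$$
The supremum of the right side over $\varphi$ is $\|Kg\|_{L_\infty}$. Therefore
$$\sup_{\|\varphi\|_{L_1}\le1}\operatorname{dist}_{L_q}(K\varphi,V)\ge c\,2^{-\ell(r-1+1/q)}M^{1/q}.\tag{19}$$
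This is the required lower bound for $d_n$. The statement about $\varrho_n$ follows from $d_n\le\varrho_n$ and (1). ∎

## 6. Besov classes

**Proof of Corollary 4.** Put $\Pi=\sum_{||t|-\ell|\le b}R_t$, where $b$ is a new large constant and $\ell\ge b$. The operator $\Pi_-=\sum_{|t|<\ell-b}R_t$ has rank at most $\varepsilon N/2$ when $b$ is large.

(a) Given $\Lambda_1,\dots,\Lambda_n$, apply Proposition 9 to the functionals $\Lambda_i\Pi K$ and the coordinates of $\Pi_-K$. The resulting function $f=Kg$ satisfies $\Pi_-f=0$ and $\|f\|_{B^r_{p,p}}\lesssim1$. By the Nikol'skii and Hölder inequalities,
$$\|f-\Pi f\|_{L_\infty}\le\sum_{|t|>\ell+b}\|R_tf\|_{L_\infty}\lesssim2^{-(\ell+b)(r-1/p)}M^{1-1/p},$$
with a constant independent of $b$. Fixing $b$ large gives $\|\Pi f\|_{L_\infty}\gtrsim2^{-\ell(r-1/p)}M^{1-1/p}$.

The function $\Pi f$ is annihilated by every $\Lambda_i$ and has $O(M)$ nonzero blocks. By Hölder's inequality, $\|\Pi f\|_{B^r_{p,\theta}}\lesssim M^{1/\theta-1/p}$. Normalizing proves the lower bound.

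(b) If $\|\varphi\|_{L_1}\le1$, then $\|R_tK\varphi\|_{L_1}\lesssim2^{-r|t|}$. Hence $\|\Pi K\varphi\|_{B^r_{1,\theta}}\lesssim_bM^{1/\theta}$, and the blocks with $|t|>\ell+b$ have total $L_1$ norm $O(2^{-(\ell+b)r}M)$.

Given a space $V$ of dimension $n$, apply (19) with $q=1$ to $V+\operatorname{range}\Pi_-$. For large fixed $b$, some $\varphi$ satisfies $\operatorname{dist}_{L_1}(\Pi K\varphi,V)\gtrsim2^{-\ell r}M$. Normalizing proves the lower bound. ∎

**Recovery of derivatives.** Consider the problem of [9]: recover $\partial^\lambda f$ in $L_\infty(\Omega)$, where $f$ has mixed Besov smoothness $(\alpha_1,\dots,\alpha_d)$. Suppose that $r=\min_j(\alpha_j-\lambda_j)$ is attained in $\mathbf c\ge2$ coordinates and that $2<p=\theta<\infty$. Then [9, Theorem 2.2.7] gives the error
$$O\big(n^{-r+1/p}(\log n)^{(\mathbf c-1)(r+1-2/p)}\big).$$
This order is sharp. The functions $\Pi f$ constructed in (a), in $\mathbf c$ variables, have mean zero in each variable. Integrate them periodically $\lambda_j$ times in these variables, multiply by $x_j^{\lambda_j}$ in each remaining variable, and rescale so that a period cell lies in $\Omega$. This linear map sends them into a fixed multiple of the class in [9], and $\partial^\lambda$ recovers a fixed multiple of the rescaled $\Pi f$. The lower bound in (a) therefore applies.

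## 7. Proof of Theorem 3

This proof does not need Theorem 6. Let $V\subset L_q$ have dimension at most $\varepsilon N$, where $\varepsilon>0$ is small. Put $\chi_I=1_I\operatorname{sgn}(K\psi_I)$.

Let $P$ be the orthogonal projection whose kernel is $\{c:\sum_Ic_I\chi_I\perp V\}$, and put $\phi_J=\sum_I(\mathrm{Id}-P)_{JI}\chi_I$. Then $\phi_J\perp V$. Since $\mathrm{Id}-P$ is a contraction, and by Lemma 5,
$$\sum_J\phi_J(y)^2\le\sum_I\chi_I(y)^2\le M,\qquad\|\phi_J\|_{q'}\lesssim1.\tag{20}$$

Put $B_{JI}=2^{\ell r}\int\chi_I\,K\psi_J\,d\mu$. By (14), $\operatorname{tr}B\gtrsim N$. By (2) and (16), $\|B\|_{HS}\lesssim\sqrt N$. Since $\|P\|_{HS}\le\sqrt{\varepsilon N}$, for small $\varepsilon$ we get
$$\sum_J\int\phi_J\,K\psi_J\,d\mu\gtrsim2^{-\ell r}N.$$

Let $\zeta_J$ be independent random variables that equal $1$ and $-1$ with probability $1/(2M)$ each, and $0$ otherwise. Put
$$f=K\sum_J\zeta_J\psi_J,\qquad g=\sum_J\zeta_J\phi_J.$$
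Then $g\perp V$ and
$$\mathbb E\int fg\,dx=\frac1N\sum_J\int\phi_J\,K\psi_J\,d\mu\gtrsim2^{-\ell r}.$$
Rosenthal's inequality and (20) give
$$\mathbb E\|g\|_{L_{q'}}^{q'}\lesssim\int\Big(\frac1M\sum_J\phi_J^2\Big)^{q'/2}dx+\frac1M\sum_J\int|\phi_J|^{q'}dx\lesssim1.$$

Let $Y_s$ be the number of boxes $J$ of shape $s$ with $\zeta_J\ne0$. Its mean is $2^\ell/M$, and its variance is at most that. Hence
$$\mathbb E\max_sY_s\le2^\ell/M+2^{\ell/2}\lesssim2^\ell/M.$$
For $1<p<\infty$ we have $\|f\|_{H^r_p}\asymp\sup_t2^{r|t|}\|D_tf\|_{L_p}$. So (12) and (15) give $\|f\|_{H^r_p}^p\lesssim2^{-\ell}\max_sY_s$, and therefore $\mathbb E\|f\|_{H^r_p}^p\lesssim1/M$.

Let $E=\sup_{u\in\mathbf H^r_p}\operatorname{dist}_{L_q}(u,V)$. Since $g\perp V$ and $p'\le q'$, Hölder's inequality gives
$$2^{-\ell r}\lesssim\mathbb E\int fg\,dx\le E\,\mathbb E\big(\|f\|_{H^r_p}\|g\|_{L_{q'}}\big)\lesssim E\,M^{-1/p}.$$
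Thus $d_n(\mathbf H^r_p,L_q)\gtrsim2^{-\ell r}M^{1/p}$, as required. ∎
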